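# The conjectures of Bloch and Tate for surfaces of geometric genus zero in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth projective surface over an algebraically closed field of any characteristic. Assume $p_g(S)=0$, or more generally $\chi(\mathcal O_S)=1-\dim\operatorname{Alb}S$. We prove that the Picard number of $S$ equals its second Betti number, and that the Albanese kernel of $S$ vanishes. No lifting to characteristic zero is assumed. This proves the Tate and Artin–Tate conjectures for these surfaces, and Bloch's conjecture for all ordinary surfaces in characteristic $p$.

## 1. Introduction

For a smooth connected projective surface $S$ over an algebraically closed field $k$, put
$$q=\dim\operatorname{Alb}S,\qquad T(S)=\ker\big(CH_0(S)_{\deg 0}\to \operatorname{Alb}S(k)\big).$$
Mumford's theorem [Mu1], and refinements such as Kerr's results on exterior products [Ke], use holomorphic forms to show that zero-cycles are nonzero. The question behind these results is whether cohomology detects every zero-cycle. Its first case is that of surfaces with $p_g=0$. In arbitrary characteristic there are two statements to prove:

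* **(T)** $\rho(S)=b_2(S)$, that is, divisors span $H^2_{\text{ét}}(S,\mathbb Q_\ell(1))$;
* **(B)** $T(S)=0$.

### Previous results

Over $\mathbb C$, (T) is the Lefschetz $(1,1)$ theorem and (B) is Bloch's conjecture [Bl]. Bloch, Kas and Lieberman [BKL] proved (B) for surfaces not of general type, and many families of general type were treated later. Proofs for all complex surfaces with $p_g=0$ have been announced by Guletskiĭ [Gu] and by OpenAI [OAI].

In characteristic $p$ there is no Lefschetz theorem, and (T) is a prediction of the Tate conjecture; see [Li]. For Enriques surfaces it is a theorem of Bombieri and Mumford [BM]. Kawabe [Ka] extended [BKL] to all characteristics. Surfaces that lift to characteristic zero can be treated by specialization. Guletskiĭ also announces (B) for surfaces defined over $\overline{\mathbb F}_p$ with $b_1=0$, but he *assumes* (T). To my knowledge, both statements were open for arbitrary surfaces of general type with $p_g=0$ in characteristic $p$.

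### New results

We use the hypothesis
$$\chi(\mathcal O_S)=1-q. \tag{$*$}$$
It holds if $p_g=0$, because the Picard scheme is then smooth. In characteristic zero it is equivalent to $p_g=0$. In characteristic $p$ it also allows $p_g>0$ with a nonreduced Picard scheme, as for non-classical Enriques and Godeaux surfaces.

**Theorem A.** *Let $S$ be a smooth connected projective surface over an algebraically closed field of any characteristic, satisfying $(*)$. Then $\rho(S)=b_2(S)$ and $T(S)=0$. More precisely, the transcendental motive $t_2(S)$ of [KMP] is zero.*

For surfaces of general type we prove an explicit statement. Call $X$ *admissible of type $r$*, where $0\le r\le 8$, if it is the blow-up at $r$ distinct points of a minimal surface $S$ of general type with
$$q=0,\qquad \chi(\mathcal O_S)=1,\qquad K_S^2=r+1.$$
Every surface of general type satisfying $(*)$ is birational to an admissible one (§6). Write $K=K_X$, so that $K^2=1$, and let
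$$R=\{\alpha\in\operatorname{Num}(X):\ \alpha\cdot K=0,\ \alpha^2=-2\}.$$

**Theorem B.** *Let $X$ be admissible, in any characteristic, and let $o\in X$ be a closed point. Then $R$ has $240$ elements, $\operatorname{Num}(X)=\mathbb ZK\oplus E_8(-1)$, and*
$$\Delta_X=o\times X+X\times o+K\times K-\frac1{60}\sum_{\alpha\in R}\alpha\times\alpha\qquad\text{in }CH^2(X\times X)_{\mathbb Q}.$$

**Corollary C.** *Let $S$ be a smooth projective geometrically connected surface over a finitely generated field, satisfying $(*)$ geometrically. Then the Tate conjecture for divisors holds for $S$. If the field is finite, then $\operatorname{Br}(S)$ is finite and the Artin–Tate formula holds. In that case the Birch and Swinnerton-Dyer conjecture holds for the Jacobian of any smooth, geometrically connected generic fibre of a fibration of $S$ over a curve.*

**Corollary D.** *Let $S$ be a smooth connected projective surface over an algebraically closed field $k$ of characteristic $p$. Assume that $H^2(S,W\mathcal O_S)$ is finitely generated over $W(k)$, for example that $S$ is ordinary. The following are equivalent:*

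1. *all Frobenius slopes on $H^2_{\rm cris}(S)$ equal $1$;*
2. *$S$ satisfies $(*)$;*
3. *$T(S_\Omega)=0$ for every algebraically closed field $\Omega\supseteq k$;*
4. *$\rho(S)=b_2(S)$.*

The implication $(4)\Rightarrow(3)$ is Bloch's conjecture in characteristic $p$. We do not prove it when $H^2(S,W\mathcal O_S)$ is not finitely generated.

**Corollary E.** *If $S$ satisfies $(*)$ and $q=0$, then for every smooth projective variety $Y$ the exterior product $CH^*(S)_{\mathbb Q}\otimes CH^*(Y)_{\mathbb Q}\to CH^*(S\times Y)_{\mathbb Q}$ is an isomorphism.*

### Method and credit

Two ideas come from [OAI], as described in [WM]. The first is to obtain a relation in $CH^2(X\times X)$ by virtual localization on a Quot scheme. The second is to run the Ellingsrud–Göttsche–Lehn recursion [EGL] in Chow groups, so that coefficients can be transported between surfaces. The virtual classes are those of [MOP, OP]. We use no result of [OAI] or [Gu].

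The complex argument uses the unimodular lattice of divisors supplied by the Lefschetz theorem. In characteristic $p$, the existence of those divisors is what has to be proved. We therefore construct one relation from the canonical class alone, in which the coefficient of the diagonal does not depend on whether any further divisor classes exist. Its constants are independent of the ground field, and ten known complex surfaces determine them. The relation then forces the $240$ roots to exist on every admissible surface. Nonreduced Picard schemes require a further ingredient, the computation of virtual classes of linear systems in §4.

**Conventions.** Chow groups have rational coefficients, except in the definition of $T(S)$. In §§2–5, $X$ is admissible, so
$$K^2=1,\qquad c_2(X)=11,\qquad b_2(X)=9,\qquad \chi(L)=1+\tfrac12L\cdot(L-K).$$
The scheme $\operatorname{Pic}^0_X$ is finite and connected. Let $\nu$ be its length, and let $\tau$ be the order of the torsion subgroup of $\operatorname{Pic}(X)$. Each numerical class contains exactly $\tau$ line bundles. Projection along a factor $X$ is denoted by $\pi$.

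## 2. A relation from localization

### 2.1. Virtual classes

We use three standard facts, valid over any field.

**(V1)** Let $V$ be a vector bundle on $X$. Let $Q$ be a projective, open and closed part of the Quot scheme of subsheaves $F\subset V$ with torsion quotient. Then $Q$ is the truncation of a derived scheme with tangent complex
$$\mathbb T_Q=R\mathcal Hom_\pi(\mathcal F,V/\mathcal F),$$
compatibly with automorphisms of $V$. In any characteristic, one can take the corresponding open part of the derived stack of perfect complexes with a map from $V$ [TV]. Since
$$\operatorname{Ext}^2(F,V/F)=\operatorname{Hom}(V/F,F\otimes K)^\vee=0,$$
this derived scheme is quasi-smooth. Hence $Q$ has a virtual class, as in [MOP, OP].

**(V2)** For a projective scheme $Z$ with a perfect obstruction theory, Siebert's formula [Si] reads
$$[Z]^{\rm vir}=\{c(\mathbb T_Z)^{-1}\cap c_F(Z)\}_{\operatorname{rk}\mathbb T_Z},$$
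where $c_F$ is Fulton's canonical class. So $[Z]^{\rm vir}$ depends only on the scheme $Z$ and on the class of $\mathbb T_Z$ in $K^0(Z_{\rm red})$. In particular, suppose $Z$ is the zero scheme of a section of a bundle $G$ on a smooth variety $Y$, and $\mathbb T_Z=T_Y-G$ in $K^0(Z_{\rm red})$. Then $[Z]^{\rm vir}$ is the localized top Chern class of the section [Fu, §14.1].

**(V3)** If $\mathbb G_m$ acts on a quasi-smooth derived scheme $Q$ of finite type, with fixed locus $i:Q^{\rm fix}\to Q$, then
$$[Q]^{\rm vir}=i_*\big(e(N)^{-1}\cap[Q^{\rm fix}]^{\rm vir}\big)$$
in localized equivariant Chow groups. Here $N$ is the moving part of $\mathbb T_Q$, and the fixed part defines $[Q^{\rm fix}]^{\rm vir}$. This is [GP] over $\mathbb C$ and [AKLPR, Corollary B] in general.

### 2.2. Rank one

For $L\in\operatorname{Pic}(X)$ and $n\ge0$, let $Q_{L,n}$ be the open and closed part of the Quot scheme of $\mathcal O_X$ whose closed points are the ideals with determinant $L^{-1}$ and $c_2=n$. Put $D_L=Q_{L,0}$.

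The scheme $D_L$ parametrizes effective divisors, and its reduced subscheme is $|L|$. Over $|L|$, the universal divisor $\mathcal D$ satisfies $\mathcal O(\mathcal D)=L\boxtimes\mathcal O(1)$. Therefore
$$\mathbb T_{D_L}=\chi(L)\,\mathcal O(1)-\mathcal O\quad\text{in }K^0(|L|). \tag{1}$$
Define $m(L)$ by
$$[D_L]^{\rm vir}=m(L)\,[\mathbb P^{\chi(L)-1}],$$
where $\mathbb P^{\chi(L)-1}\subset|L|$ is a linear subspace. If there is no such nonempty subspace, the virtual class is zero and we put $m(L)=0$.

The Hilbert scheme $X^{[n]}$ is smooth and irreducible of dimension $2n$ [Fo]. Let $\mathcal Z$ be its universal subscheme and $\mathcal I$ the universal ideal. For a line bundle $M$, write $M^{[n]}=\pi_*(M\otimes\mathcal O_{\mathcal Z})$.

**Lemma 2.1.** *We have $Q_{L,n}\cong D_L\times X^{[n]}$, with universal subsheaf $\mathcal I(-\mathcal D)$, and*
$$[Q_{L,n}]^{\rm vir}=e(G)\cap\big([D_L]^{\rm vir}\times[X^{[n]}]\big),\qquad G=\big(\pi_*\mathcal O_{\mathcal Z}(K-\mathcal D)\big)^\vee .$$

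*Proof.* A family $\mathcal F\subset\mathcal O$ of nonzero ideals with flat quotient has a locally free resolution of length one. Its maximal minors define a map $\mathcal F\to\det\mathcal F$, which is injective on each fibre with cokernel of length $n$. Thus $\mathcal F=\mathcal I_Z\otimes\det\mathcal F$ for a flat family $Z$ of finite subschemes. As $Z$ has codimension two in each fibre, the inclusion $\mathcal F\to\mathcal O$ extends uniquely to $\det\mathcal F$. The extension defines a relative Cartier divisor. This gives the product decomposition.

In $K$-theory we have $T_{X^{[n]}}=R\pi_*\mathcal O-R\mathcal Hom_\pi(\mathcal I,\mathcal I)$. Serre duality gives $R\mathcal Hom_\pi(\mathcal O_{\mathcal Z},\mathcal O(\mathcal D))=G[-2]$. Hence
$$\mathbb T_{Q_{L,n}}=R\mathcal Hom_\pi(\mathcal I,\mathcal O(\mathcal D))-R\mathcal Hom_\pi(\mathcal I,\mathcal I)=\mathbb T_{D_L}+T_{X^{[n]}}-G.$$
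This is also the class of the product obstruction theory with an extra obstruction summand $G$. Now apply (V2). ∎

### 2.3. Rank two

Let $\mathfrak t$ be the standard character of $\mathbb G_m$, and put $t=c_1(\mathfrak t)$, $\mathfrak t_1=1$, $\mathfrak t_2=\mathfrak t$.

We attach a cycle $C(L)$ to each line bundle $L$. Put $L_1=L$ and $L_2=4K-L$, and suppose first that $\chi(L_1),\chi(L_2)\ge1$. For $n_1,n_2\geq 0$ with $n_1+n_2=6-L_1\cdot L_2$, set
$$B=\mathbb P^{\chi(L_1)-1}\times\mathbb P^{\chi(L_2)-1}\times X^{[n_1]}\times X^{[n_2]},$$
with hyperplane classes $h_1,h_2$ and universal ideals $\mathcal I_1,\mathcal I_2$. Define
$$\mathcal F_i=\mathcal I_i\otimes L_i^{-1}\otimes\mathcal O(-h_i)\otimes\mathfrak t_i,\qquad G_i=\big((K-L_i)^{[n_i]}\big)^\vee\otimes\mathcal O(h_i),$$
$$N=\sum_{i\ne j}\Big(R\mathcal Hom_\pi(\mathcal F_i,\mathcal O\otimes\mathfrak t_j)-R\mathcal Hom_\pi(\mathcal F_i,\mathcal F_j)\Big).$$
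Let $\gamma_1,\gamma_2$ be the two pullbacks to $B\times X\times X$ of the equivariant class $c_2(\mathcal F_1\oplus\mathcal F_2)$. Let $\operatorname{pr}$ be the projection to $X\times X$. Put
$$C(L)=\sum_{n_1,n_2}\ \operatorname{Coeff}_{t^{-6}}\ \operatorname{pr}_*\!\left(\frac{e(G_1)\,e(G_2)}{e(N)}\,\gamma_1\gamma_2\right)\in CH^2(X\times X). \tag{2}$$
Riemann–Roch shows that the pushforward is homogeneous of degree $-4$, so this coefficient does have codimension two. The definition does not require $L_1$ or $L_2$ to be effective. If some $\chi(L_i)\le0$, or if $L_1\cdot L_2>6$, put $C(L)=0$.

**Proposition 2.2.** *In $CH^2(X\times X)$,*
$$\sum_{L\in\operatorname{Pic}(X)}m(L)\,m(4K-L)\,C(L)=0 .$$

*Proof.* Let $V=\mathcal O\otimes\mathfrak t_1\oplus\mathcal O\otimes\mathfrak t_2$. Let $Q$ be the open and closed part of its Quot scheme whose closed points are the rank two subsheaves $F$ with $\det F\cong\mathcal O(-4K)$ and $\deg c_2(F)=6$. Its virtual dimension is
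$$\chi(F,V)-\chi(F,F)=4-(-4)=8.$$
Cap $[Q]^{\rm vir}\times[X\times X]$ with the two pullbacks of the equivariant class $c_2(\mathcal F)$, and push forward to $X\times X$. The result has degree $-4$ in $CH^*(X\times X)[t]$, so it is zero.

A family of subsheaves of $V$ is fixed exactly when it is the direct sum of its two weight pieces. So the fixed scheme is the disjoint union of the products $Q_{L_1,n_1}\times Q_{L_2,n_2}$ with
$$L_1+L_2=4K,\qquad L_1\cdot L_2+n_1+n_2=6.$$
The fixed part of $\mathbb T_Q$ is the sum of the two rank one tangent complexes. By (V2) and Lemma 2.1, the virtual class of this product is $m(L_1)m(L_2)\,e(G_1)e(G_2)\cap[B]$. The moving part of $\mathbb T_Q$ restricts to $N$ on $B$. Apply (V3) and take the coefficient of $t^{-6}$. ∎

## 3. Universality

Call a class in $CH^2(X\times X)$ *negligible* if it is a linear combination of classes
$$K\times D,\qquad D\times K,\qquad z\times X,\qquad X\times z,$$
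where $D$ is a divisor and $z$ a zero-cycle. Write $\equiv$ for equality modulo negligible classes.

**Proposition 3.1.** *We have*
$$C(L)\equiv a(L^2,L\cdot K)\,\Delta_X+b(L^2,L\cdot K)\,L\times L,$$
*where the $\mathbb Q$-valued functions $a,b$ do not depend on the admissible surface, its type, or the ground field.*

*Proof.* We give the recursion of [EGL] in a form that works in every characteristic. On $X^{[n_1]}\times X^{[n_2]}\times X^d$, call a class *tautological* if it is a polynomial in:

* the classes $\operatorname{ch}_j(\mathcal I_i)$, pulled back using any of the factors $X$;
* the diagonals $\Delta_{uv}$;
* the classes $K$, $L$ and $c_2(X)$ on any factor.

Call such a polynomial *universal* if its coefficients depend only on $n_1,n_2,L^2$ and $L\cdot K$.

*Step 1.* For a $K$-class $W$ of rank $w$ with trivial torus action,
$$e(W\otimes\mathfrak t^{\pm1})=\sum_j c_j(W)(\pm t)^{w-j}.$$
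All ranks occurring in (2) are determined by $n_1,n_2,L^2$ and $L\cdot K$. By Grothendieck–Riemann–Roch, the Chern characters of the $G_i$ and of the two weight pieces of $N$ are pushforwards, along an extra factor $X$, of universal polynomials in tautological classes and $h_1,h_2$. A product of such pushforwards is a pushforward along several extra factors. Integrate over the two projective spaces. Each summand of (2) becomes a sum of pushforwards of universal tautological classes to the first two factors $X$.

*Step 2.* We replace a factor $X^{[n+1]}$ by $X^{[n]}\times X$. Choose a locally free resolution $0\to W_1\to W_0\to\mathcal I\to0$ on $X^{[n]}\times X$. The scheme
$$\sigma:\ Y=\mathbb P(\mathcal I)\to X^{[n]}\times X$$
of rank one quotients is the zero scheme of a section of $W_1^\vee(1)$ on $\mathbb P(W_0)$. Let $[Y]'\in CH_{2n+2}(Y)$ be the localized top Chern class, and put $\xi=c_1(\mathcal O(1))$. The projective bundle formula gives
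$$\sigma_*(\xi^j\cap[Y]')=c_j(W_1^\vee-W_0^\vee)=(-1)^jc_j(-\mathcal I). \tag{3}$$

Let $\Gamma\subset Y\times X$ be the graph of $Y\to X$. The kernel of the universal surjection defines a morphism $\psi:Y\to X^{[n+1]}$, with an exact sequence
$$0\to\psi^*\mathcal I^{(n+1)}\to\mathcal I^{(n)}\to\mathcal O(1)\otimes\mathcal O_\Gamma\to0. \tag{4}$$
Over the open set of reduced subschemes, the section defining $Y$ is transversal and $\psi$ is étale of degree $n+1$. Since $X^{[n+1]}$ is irreducible of dimension $2n+2$, we get
$$\psi_*[Y]'=(n+1)[X^{[n+1]}].$$

Pull a tautological class back along $\psi$, divide by $n+1$, and push it forward along $\sigma$. This does not change its pushforward to the first two factors $X$. By (3), (4) and $\operatorname{ch}(\mathcal O_\Delta)=\Delta\cdot\operatorname{td}(X)^{-1}$, the result is again tautological, by a rule independent of $X$ and $k$. Repeating this, we reach universal polynomials on powers $X^d$.

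*Step 3.* To a monomial on $X^d$, attach the graph on $\{1,\dots,d\}$ whose edges are its diagonal factors. The excess intersection formula $\Delta^2=\Delta_*c_2(X)$ reduces each connected component to a small diagonal multiplied by a monomial in $K$, $L$ and $c_2(X)$.

A component containing neither $1$ nor $2$ integrates to one of the numbers $0$, $K^2=1$, $c_2=11$, $L\cdot K$ or $L^2$. If $1$ and $2$ lie in the same component, the codimension two pushforward is a universal multiple of $\Delta_X$. Otherwise it is a universal multiple of an exterior product of two monomials. Such a product is either $L\times L$ or negligible. ∎

We need to evaluate only one contribution.

**Lemma 3.2.** *If $L$ has numerical class $2K+\alpha$ with $\alpha\in R$, then $C(L)\equiv\alpha\times\alpha$.*

*Proof.* Here $\chi(L_1)=\chi(L_2)=1$ and $L_1\cdot L_2=6$, so $B$ is a point. Since $\chi(\pm2\alpha)=-3$, we have $N=4\mathfrak t+4\mathfrak t^{-1}$ and $e(N)=t^8$. Also
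$$c_2(\mathcal F_1\oplus\mathcal F_2)=L_1L_2-tL_1.$$
Hence $C(L)=L\times L\equiv\alpha\times\alpha$. ∎

## 4. The multiplicities

Let $E_1,\dots,E_r$ be the exceptional curves of $X\to S$. For $I\subset\{1,\dots,r\}$, possibly empty, put $E_I=\sum_{i\in I}E_i$. We identify classes on $S$ with their pullbacks.

Call a line bundle $L$ with $\chi(L)\ge1$ *positive* if $L\cdot K\ge1$, and *negative* if $L\cdot K\le0$. The involution $L\mapsto K-L$ exchanges the two kinds.

**Lemma 4.1.** *The effective negative line bundles are exactly the $\mathcal O(E_I)$.*

*Proof.* We have $E_I^2=E_I\cdot K=-|I|$, so $\chi(E_I)=1$ and $E_I$ is negative.

Conversely, let $L=L_0+\sum u_iE_i$ be effective and negative, with $L_0\in\operatorname{Pic}(S)$. Then $L_0$ is effective. Negativity means that $(2L-K)^2\ge1$ and $(2L-K)\cdot K<0$. The classes $K$ and $K_S$ lie in the same component of the cone $\{x^2>0\}$, so $(2L_0-K_S)\cdot K_S<0$. Moreover,
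$$(2L_0-K_S)^2\ge1+\sum_i(2u_i-1)^2\ge1+r=K_S^2 .$$
The Hodge index theorem now gives $(2L_0-K_S)\cdot K_S\le-K_S^2$, that is, $L_0\cdot K_S\le0$.

Since $K_S$ is nef, equality holds throughout. Thus each $u_i\in\{0,1\}$, and $L_0$ is numerically trivial. Being effective, $L_0$ is trivial. ∎

**Proposition 4.2.** *Suppose $\chi(L)\ge1$. Then*
$$m(L)=\begin{cases}1&\text{if }L=E_I\text{ for some }I,\\ 0&\text{for all other negative }L,\\ \nu-1&\text{if }L=K-E_I\text{ for some }I,\\ \nu&\text{for all other positive }L.\end{cases}$$

When $p_g=0$ this is easy. Then $\nu=1$ and $|K-E_I|$ is empty. For the other positive $L$, the scheme $D_L=|L|$ has obstruction bundle $H^1(L)\otimes\mathcal O(1)$. The work below is needed for nonreduced Picard schemes.

*Proof.* The system $|E_I|$ is a point, and $\mathcal O_{E_I}(E_I)$ has no cohomology. So $D_{E_I}$ is a reduced unobstructed point and $m(E_I)=1$. Lemma 4.1 handles the other negative bundles.

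Put $g=h^1(\mathcal O_X)=h^2(\mathcal O_X)$. By the structure theorem for finite connected group schemes over a perfect field,
$$P:=\operatorname{Pic}^0_X=\operatorname{Spec}A,\qquad A=O/J.$$
Here $(O,\mathfrak m)$ is the local ring of $\mathbb A^g$ at the origin, and $J=(f_1,\dots,f_g)\subset\mathfrak m^2$.

Let $\mathcal P$ be a Poincaré bundle on $X\times P$. The complex $R\pi_*(L\otimes\mathcal P)$ is represented, compatibly with base change, by a minimal complex
$$A^{h^0(L)}\xrightarrow{\,M\,}A^{h^1(L)}\xrightarrow{\,y\,}A^{h^2(L)}. \tag{5}$$
Consequently, as schemes,
$$D_L=\{Ms=0\}\subset P\times\mathbb P^{h^0(L)-1}, \tag{6}$$
where $s$ is the column of homogeneous coordinates. Lift $M,y$ to matrices $\tilde M,\tilde y$ on a small neighbourhood $U_0$ of $0\in\mathbb A^g$.

**Case 1: $L$ is positive and not of the form $K-E_I$.** By Lemma 4.1 and Serre duality, $h^2(L)=0$. By (6), $D_L$ is the zero scheme of the section $(f,\tilde Ms)$ of $\mathcal O^g\oplus\mathcal O(1)^{h^1(L)}$ on $U_0\times\mathbb P^{h^0(L)-1}$. This presentation has the virtual tangent class (1). So (V2) gives
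$$[D_L]^{\rm vir}=\nu\,c_1(\mathcal O(1))^{h^1(L)}\cap[\,|L|\,],$$
and $m(L)=\nu$.

**Case 2: $L=K-E_I$.** The section of $\mathcal O(E_I)$ induces isomorphisms $H^i(L)\cong H^i(K)$. Thus the ranks in (5) are $g,g,1$, and the cup product
$$H^2(\mathcal O_X)\times H^0(L)\to H^2(L)\cong k \tag{7}$$
is a perfect pairing. If $g=0$, then $m(L)=0=\nu-1$. Assume $g\ge1$.

*(a) The entries of $\tilde y$ generate $\mathfrak m$.* The dual of (5) computes $R\pi_*(\mathcal O(E_I)\otimes\mathcal P^{-1})$. As in (6), the subscheme $\{y=0\}\subset P$ is therefore isomorphic to $D_{E_I}$, a reduced point. Since $J\subset\mathfrak m^2$, the claim follows.

*(b) The entries of $\tilde y\tilde M$ generate $J$.* They lie in $J$. Suppose they do not generate it. Then there is an ideal $J'\subset J$, containing these entries and $\mathfrak mJ$, with $J/J'=k\epsilon$ one-dimensional. Put $A'=O/J'$, and let $\omega\in H^2(\mathcal O_X)$ be the obstruction to lifting $\mathcal P$ to $A'$.

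Given a complex $C$ of free $A$-modules, lift its terms and its differential to $A'$ and write $\tilde d^{\,2}=\epsilon\theta$. Then $\theta$ induces a map $H^0(C\otimes k)\to H^2(C\otimes k)$. This map is natural in $C$. Indeed, if $\tilde\varphi$ lifts a chain map and $\tilde d\tilde\varphi-\tilde\varphi\tilde d=\epsilon\eta$, then $\theta\varphi-\varphi\theta=d\eta+\eta d$.

For the complex (5) this map is zero, because $\tilde y\tilde M=0$ over $A'$. For a Čech complex of $L\otimes\mathcal P$, lift the transition functions to $\tilde u_{ij}$. On a $0$-cochain $s$ we get
$$(\tilde d^{\,2}s)_{ijl}=(\tilde u_{ij}\tilde u_{jl}-\tilde u_{il})\,s_l ,$$
so the map is cup product with $\omega$. The two complexes are quasi-isomorphic, and (7) is perfect. Hence $\omega=0$.

A lift of $\mathcal P$ gives an algebra section $A\to A'$ of the quotient map. It is surjective on cotangent spaces because $J\subset\mathfrak m^2$, so it is surjective. This is impossible, since $A'$ has greater length than $A$.

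*(c) A cycle identity.* Let $U$ be the affine space of pairs $(\mathbf y,\mathbf M)$, where $\mathbf y$ is a row of length $g$ and $\mathbf M$ is a $g\times g$ matrix. The scheme $Z=\{\mathbf y\mathbf M=0\}$ is a complete intersection of codimension $g$. Its components are $Z_0=\{\mathbf y=0\}$ and the closure $Z_1$ of $Z\cap\{\mathbf y\ne0\}$. Both have multiplicity one, because the equations are transversal wherever $\mathbf M$ is invertible or $\mathbf y\neq0$.

On $U\times\mathbb P^{g-1}$ consider the bundle of rank $2g-1$
$$G=\ker\big(\mathcal O^g\oplus\mathcal O(1)^g\to\mathcal O(1)\big),\qquad (u,v)\mapsto us-\mathbf yv .$$
Let $\tilde Z$ be the zero scheme of its section $(\mathbf y\mathbf M,\mathbf Ms)$. Where $\mathbf y\ne0$, the scheme $\tilde Z$ is smooth and irreducible of codimension $2g-1$. Its locus $\mathbf y=0$ has codimension $2g$, so it is not a component. Thus the section is regular. Moreover $\tilde Z$ maps birationally onto $Z_1$, since $\mathbf M$ has rank $g-1$ at a general point of $Z_1$. Therefore
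$$[Z]=[Z_0]+\operatorname{pr}_{U*}[\tilde Z].$$

Apply the refined Gysin map of $(\tilde y,\tilde M):U_0\to U$. It commutes with proper pushforward and with localized top Chern classes [Fu, Chapters 6, 8 and 14]. By (b), after shrinking $U_0$, the left side becomes $[P]$, of degree $\nu$. By (a), the pullback of $[Z_0]$ has degree $1$.

By (b) and (6), the pulled-back section of $G$ has zero scheme $D_L$. The virtual tangent class of this presentation is $\mathcal O(1)-\mathcal O$, which agrees with (1). By (V2), the last term has degree $m(L)$. Hence $\nu=1+m(L)$. ∎

## 5. Proof of Theorem B

### Step 1. The form of the relation

By Proposition 4.2, for every $L$,
$$m(L)=\nu\,\mathbf 1_{L\text{ positive}}+\varepsilon(L),$$
where $\varepsilon(E_I)=1$, $\varepsilon(K-E_I)=-1$, and $\varepsilon=0$ otherwise. If $\varepsilon(L)\ne0$, then $L\cdot K_S\le K_S^2$. Hence $\varepsilon(L)\,\varepsilon(4K-L)=0$ for all $L$. We substitute into Proposition 2.2.

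*Terms without $\varepsilon$.* Here $L$ and $4K-L$ are both positive. Since $K^2=1$, we have $\operatorname{Num}(X)=\mathbb ZK\oplus\Lambda$. The lattice $\Lambda=K^\perp$ is even and negative definite. We assume nothing about its rank.

Write the class of $L$ as $jK+\lambda$ with $\lambda\in\Lambda$. The two positivity conditions say that $1\le j\le3$ and
$$j(j-1)+\lambda^2\ge0,\qquad(4-j)(3-j)+\lambda^2\ge0 .$$
So the class of $L$ is $K$, $2K$, $3K$, or $2K+\alpha$ with $\alpha\in R$. By Proposition 3.1 and Lemma 3.2, these terms contribute
$$\nu^2\tau\Big(c\,\Delta_X+\sum_{\alpha\in R}\alpha\times\alpha\Big)$$
modulo negligible classes, where $c=a(1,1)+a(4,2)+a(9,3)$ is an absolute constant.

*Terms with one factor $\varepsilon$.* Put $s=|I|$. The bundle $4K-E_I$ is always positive, with $\chi=7+3s$. The bundle $3K+E_I$ has $\chi=4-3s$, and it is positive exactly when $s\le1$. For $s\ge 2$ we have $C(K-E_I)=C(3K+E_I)=0$ by definition. So the terms belonging to $I$ contribute
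$$\nu\big(C(E_I)+C(4K-E_I)-C(K-E_I)-C(3K+E_I)\big).$$
The intersection numbers of these four bundles depend only on $s$. By Proposition 3.1, the contribution is
$$\equiv\nu\,(a_s\Delta_X+b_s\,E_I\times E_I)$$
for absolute constants $a_s,b_s$, where we take $b_0=0$.

Dividing by $\nu$, we obtain on every admissible surface, in every characteristic,
$$\nu\tau\Big(c\,\Delta_X+\sum_{\alpha\in R}\alpha\times\alpha\Big)+\sum_{I\subset\{1,\dots,r\}}\big(a_{|I|}\Delta_X+b_{|I|}\,E_I\times E_I\big)\equiv0. \tag{8}$$

### Step 2. The constants

Let $H$ be the orthogonal complement of $K$ in $H^2_{\text{ét}}(X,\mathbb Q_\ell(1))$, where $\ell\neq\operatorname{char}k$. It has dimension $8$. Let a correspondence act on $H$ by its usual action followed by orthogonal projection. Then $\Delta_X$ acts as the identity, and negligible classes act as zero. The class $L\times L$ acts by $x\mapsto(L\cdot x)\bar L$, where $\bar L=L-(L\cdot K)K$.

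Suppose that $X$ is a *complex* admissible surface. Then $\nu=1$ and $p_g=0$. By the Lefschetz theorem and Poincaré duality, $\Lambda$ is unimodular of rank $8$. It is even and negative definite, so $\Lambda\cong E_8(-1)$. The operator $\sum_{\alpha\in R}\alpha\times\alpha$ commutes with the Weyl group and has trace $-480$, so it acts on $H$ as $-60$. Thus (8) gives
$$\Big(\tau(c-60)+\sum_Ia_{|I|}\Big)x+\sum_Ib_{|I|}(E_I\cdot x)\bar E_I=0\qquad(x\in H). \tag{9}$$

Minimal complex surfaces of general type with $p_g=q=0$ exist for each $K_S^2=1,\dots,9$; see [BCP]. For $K_S^2=1$ there are the classical Godeaux surface, with $\tau=5$, and Barlow's simply connected surface [Ba], with $\tau=1$. For these two surfaces, (9) reads
$$5(c-60)+a_0=0,\qquad (c-60)+a_0=0.$$
Hence $c=60$ and $a_0=0$.

Now let $1\le r\le8$, and suppose that $a_s=b_s=0$ for all $s<r$. Apply (9) to a complex admissible surface of type $r$. With $I=\{1,\dots,r\}$, it becomes
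$$a_rx+b_r(E_I\cdot x)\bar E_I=0\qquad(x\in H).$$
The second operator has rank at most one and $\dim H=8$, so $a_r=0$. Since $\bar E_I^2=-r-r^2\ne0$, also $b_r=0$. By induction, all the $a_s$ and $b_s$ vanish.

### Step 3. Conclusion

Return to an arbitrary admissible surface over $k$. The constants in (8) are absolute and $\nu\tau\neq0$, so
$$60\,\Delta_X+\sum_{\alpha\in R}\alpha\times\alpha\equiv0. \tag{10}$$
Acting on $H$, this gives
$$60\,x=-\sum_{\alpha\in R}(\alpha\cdot x)\,\alpha\qquad\text{for all }x\in H.$$
So $R$ spans $H$, and $\rho(X)=9$. Taking traces gives $480=2|R|$. The only simply laced root system of rank $8$ with $240$ roots is $E_8$. Its root lattice is unimodular, so $\Lambda=E_8(-1)$.

Negligible classes and the classes $\alpha\times\alpha$ kill zero-cycles of degree zero. Hence (10) gives $CH_0(X)=\mathbb Q\,o$. It follows that $\Delta_X$ lies in the span of $o\times X$, $X\times o$ and exterior products of divisors. By the Künneth formula, this span injects into cohomology. The formula of Theorem B holds in cohomology by the preceding paragraph, so it holds in $CH^2(X\times X)$. ∎

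## 6. Proofs of Theorem A and the corollaries

We use the following properties of the transcendental motive [KMP]. It is a birational invariant. Its cohomology has dimension $b_2-\rho$, and its Chow group is $T(S)_{\mathbb Q}$. By [KMP, Theorem 7.4.3], $\operatorname{End}(t_2(S))$ is the quotient of $CH^2(S\times S)$ by the subvarieties that fail to dominate one of the factors.

The group $T(S)$ is torsion free, by Roitman [Ro] and Milne [Mi2]. So it suffices to prove $t_2(S)=0$.

**Proof of Theorem A.** We may assume that $S$ is minimal.

*Surfaces of general type.* Noether's formula, $(*)$ and $c_2=2-4q+b_2$ give
$$K_S^2+b_2=10-8q.$$
Both terms on the left are positive, so $q\le1$. If $q=1$, an ample class and a fibre of the Albanese map show that $b_2\ge2$, which is impossible. Hence $q=0$ and $1\le K_S^2\le9$. Blowing up $K_S^2-1$ distinct points gives an admissible surface $X$. Theorem B shows that the identity of $t_2(X)$ is zero.

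*Other surfaces.* We follow [BKL, Ka]. Ruled surfaces have $t_2=0$. K3 and abelian surfaces do not satisfy $(*)$. By the classification [BM], every remaining surface has a genus one fibration. If it is quasi-elliptic, then $S$ is dominated by a ruled surface, so $t_2(S)=0$.

If it is elliptic, let $J$ be its relatively minimal Jacobian fibration. Kawabe [Ka] proves that the Chow motives of $S$ and $J$ are isomorphic, and that $t_2(S)\cong t_2(J)$. Thus the two surfaces have the same Betti numbers. Both have $K^2=0$, so $J$ also satisfies $(*)$. Since $12\chi(\mathcal O_J)$ is the degree of the minimal discriminant, $q\le1$.

If $q=0$, then $J$ is an elliptic surface over $\mathbb P^1$ with a section and $\chi=1$. It is therefore rational.

If $q=1$, then $J$ has no singular fibres and $b_2(J)=2=\rho(J)$. An elliptic scheme over a proper curve becomes constant on a finite étale cover, so $J$ is dominated by a product of curves. Thus $t_2(J)$ is finite-dimensional and has zero cohomology. By [Ki], it is zero. ∎

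**Proof of Corollary C.** Theorem A gives $\operatorname{NS}(\bar S)\otimes\mathbb Q_\ell=H^2_{\text{ét}}(\bar S,\mathbb Q_\ell(1))$. Taking Galois invariants gives the Tate conjecture. Over a finite field, that conjecture implies the finiteness of $\operatorname{Br}(S)$ and the Artin–Tate formula [Ta, Mi1]; see also [LLR]. Finiteness of $\operatorname{Br}(S)$ implies finiteness of the Tate–Shafarevich group of the Jacobian of the generic fibre. This implies the Birch and Swinnerton-Dyer conjecture for that Jacobian [KT]. ∎

**Proof of Corollary D.** Condition $(*)$ is stable under field extension, so $(2)\Rightarrow(3)$ is Theorem A. The implication $(3)\Rightarrow(4)$ is Bloch's form of Mumford's theorem [Bl, Appendix to Lecture 1]. The implication $(4)\Rightarrow(1)$ holds because divisor classes have slope $1$.

Assume (1). The space $H^2(S,W\mathcal O)_{\mathbb Q}$ is the part of crystalline cohomology with slopes in $[0,1)$ [Il], so it vanishes. Hence $H^2(S,W\mathcal O)$ has finite length. Consider the exact sequence
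$$H^1(W\mathcal O)\to H^1(\mathcal O)\to H^2(W\mathcal O)\xrightarrow{V}H^2(W\mathcal O)\to H^2(\mathcal O)\to0 .$$
The image of the first map is the tangent space of the reduced Picard scheme [Mu2, Lecture 27], which has dimension $q$. The kernel and cokernel of $V$ have equal length. So $h^1(\mathcal O)-q=h^2(\mathcal O)$, which is $(*)$. ∎

**Proof of Corollary E.** When $q=0$ and $t_2(S)=0$, the decomposition of [KMP] reads $h(S)=\mathbb 1\oplus\mathbb L^{\oplus b_2}\oplus\mathbb L^{\otimes2}$. Tensor with $h(Y)$ and take Chow groups. ∎
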